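\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\UU}{\mathbb U}
\newcommand{\NN}{\mathbb N}
\newcommand{\cl}[1]{\langle #1\rangle}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}

\title{Graphs with a Forbidden Induced Forest are $\chi$-bounded}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every forest $F$, graphs with bounded clique number and no induced copy of $F$ have bounded chromatic number. This settles the Gy\'arf\'as--Sumner conjecture. With a construction of Aubian and Kuffner, it also determines when excluding a tournament and all orientations of a connected graph bounds the dichromatic number.
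\end{abstract}

\maketitle

\section{Introduction and notation}

A class of graphs is $\chi$-bounded if the chromatic number of its members is at most a function of their clique number. Erd\H{o}s's graphs of large girth and chromatic number \cite{E59} show that $F$-free graphs can be $\chi$-bounded only when $F$ is a forest. Gy\'arf\'as \cite{G75} and Sumner \cite{S81} conjectured the converse. Gy\'arf\'as \cite{G87} proved it for paths, Kierstead and Penrice \cite{KP94} for trees of radius two, and Scott \cite{S97} for subdivided stars. A few more families of trees were added in \cite{KZ04,CSS19,SS20a}; see the survey \cite{SS20}. For an arbitrary forest, the conjecture was known inside special classes, such as graphs of bounded boxicity \cite{DY26} and nearly full set-defined classes \cite{ABHSZ26}. In general, Nguyen, Scott and Seymour \cite{NSS24} bounded the chromatic number by $n^{o(1)}$ for $n$-vertex graphs of bounded clique number, and Bierbaumer and Buci\'c \cite{BB26} lowered this to $(\log n)^{O(1)}$.

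\smallskip

Aboulker, Charbit and Naserasr \cite{ACN21} asked which finite sets of forbidden induced subdigraphs bound the dichromatic number, a question that contains the Gy\'arf\'as--Sumner conjecture. Aubian and Kuffner \cite{AK26} showed that, in oriented graphs, forbidding $\vec C_3$ and all orientations of the claw is not enough. We prove the Gy\'arf\'as--Sumner conjecture in full (Theorem~\ref{thm:main}). The two results together answer the question for oriented graphs when one forbids a tournament and all orientations of a connected graph (Corollary~\ref{cor:di}).

\smallskip

The proof uses compactness and gives no explicit bound. It has two parts. Suppose that $G$ excludes an induced tree and that its neighbourhoods have bounded chromatic number. We first show that each vertex can be given a list of boundedly many vertices, so that the lists of the two ends of any edge share a vertex adjacent to one of these ends. Proposition~\ref{prop:common} is a stronger form of this statement. We then show that, if $\chi(G)$ is infinite, the tree can be built from an edge whose ends share as little information as possible (Proposition~\ref{prop:finite}).

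Model theory was applied to the chromatic number by Halevi, Kaplan and Shelah \cite{HKS20}, and VC-dimension by {\L}uczak and Thomass\'e \cite{LT10}. The maximal separated set in Lemma~\ref{lem:step} is in the spirit of arguments in \cite{KP94,S97}.

\bigskip

A graph is \emph{$F$-free} if it has no induced copy of $F$. For a set $Z$ of vertices, $N(Z)$ is the union of the neighbourhoods of its members, and $N[Z]=Z\cup N(Z)$. We write $T_{n,j}$ for the rooted tree of depth $j$ in which each vertex of depth less than $j$ has $n$ children. The \emph{height} of one of its vertices is $j$ minus its depth. From model theory we use only types, elementary submodels and saturation, as in \cite{TZ12}.

\section{Construction and proof}

Fix integers $D\ge2$ and $r,\tau\ge1$. Let $G$ be a $T_{D,r}$-free graph with vertex set $\NN$ and finite components, in which each neighbourhood $N(v)$ is partitioned into stable sets $N_1(v),\dots,N_\tau(v)$. Our goal is to show that $\chi(G)$ is finite. A \emph{$j$-tree} is an induced copy of $T_{D,j}$, with its root.

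View $\NN$ as a structure with a symbol for every element, function and relation. Call a set \emph{small} if its size is at most $2^{\aleph_0}$. Let $\UU$ be an elementary extension that is $\kappa$-saturated and strongly $\kappa$-homogeneous, for some $\kappa>2^{\aleph_0}$. Thus a small set of formulas has a solution in $\UU$ whenever each finite subset has one, and tuples of the same type are conjugate under an automorphism. The graph $G$ and the stable sets $N_\gamma(v)$ extend to $\UU$, which has no $r$-tree. We work in $\UU$ from now on. The words ``finite'' and ``integer'' keep their ordinary meaning.

A set is \emph{internal} if it is definable with parameters and bounded in the order of $\UU$. Internal sets, like finite tuples, are coded by elements. We may therefore quantify over them, and first-order statements about finite sets transfer to them.

For a small set $B$, let $\cl B$ be the set of values of the named functions on tuples from $B$. We call such a set a \emph{model}, and abbreviate $B\cup\{x\}$ to $Bx$. Since all functions are named, $\cl B$ is an elementary submodel of $\UU$. In particular, every non-empty $B$-definable set meets $\cl B$, and every finite $B$-definable set is contained in $\cl B$. The intersection of two models is a model.

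\subsection*{Two facts about VC-dimension}

Call a relation between tuples $a$ and $b$ \emph{simple} if it is a Boolean combination of conditions on $a$ alone, conditions on $b$ alone, and conditions ``$f(a)=g(b)$'' or ``$f(a)$ is adjacent to $g(b)$'', all definable with parameters. The next two lemmas are essentially known; see \cite{BLLPT15} and \cite{M04} respectively.

\begin{lemma}\label{lem:vc}
Every simple relation has finite VC-dimension.
\end{lemma}

\begin{proof}
Finite VC-dimension is preserved by Boolean combinations, so it suffices to treat adjacency. Suppose that neighbourhoods shatter a very large finite set $A$, and pick $a\in A$. As $A$ lies in a neighbourhood, $A\setminus\{a\}$ contains a large stable set $A'$. Each subset of $A'$ is the trace of the neighbourhood of a vertex of $N(a)$, so some $N_\gamma(a)$ gives at least $2^{|A'|}/\tau$ traces. By the Sauer--Shelah lemma, these traces shatter a large set $A''\subseteq A'$. Both $A''$ and $N_\gamma(a)$ are stable. We obtain an $r$-tree by placing one side of its bipartition in $A''$ and the other in $N_\gamma(a)$, using spare elements of $A''$ to make the required traces distinct and non-empty.
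\end{proof}

Given a relation between $A$ and $B$, a subset of $A$ \emph{dominates} $B$ if each element of $B$ is related to one of its members.

\begin{lemma}\label{lem:net}
For each $d$ there is an integer $m$ with the following property. Consider a definable relation of VC-dimension at most $d$ between internal sets $A$ and $B$, such that no set of at most $m$ elements of $A$ dominates $B$. Then:
\begin{enumerate}
\item[(a)] there are at most $m$ elements of $B$ such that no element of $A$ is related to all of them;
\item[(b)] if $A=B$, there are $b_1,\dots,b_D\in B$ such that $b_i$ is not related to $b_{i'}$ whenever $i\ne i'$.
\end{enumerate}
\end{lemma}

\begin{proof}
By transfer we may take $A$ and $B$ finite. We use the $\varepsilon$-net theorem \cite{HW87}: given a probability measure and a set system of bounded VC-dimension, some set of bounded size meets all members of measure at least $\varepsilon$. It applies on both sides, since the dual system also has bounded VC-dimension.

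Let $\varepsilon=D^{-2}$. If $m$ is large, no probability measure on $A$ gives measure at least $\varepsilon$ to the set related to each $b\in B$. By the minimax theorem, some probability measure on $B$ gives measure less than $\varepsilon$ to the set related to each $a\in A$. A $\frac12$-net for the complements of these sets gives (a). A sequence of $D$ independent samples satisfies (b) with positive probability.
\end{proof}

\subsection*{A hierarchy of ideals}

Let $M$ be a model. An \emph{ideal over $M$} is a family of internal sets that is closed under internal subsets and finite unions, and is a union of $M$-definable families. A \emph{piece} of the ideal is a non-empty $M$-definable subfamily closed under internal subsets. The pieces form a small directed family whose union is the ideal. A vertex is \emph{$\cJ$-generic over $B$} if it lies in no $B$-definable member of the ideal $\cJ$. By saturation, an internal set that is not in $\cJ$ contains such a vertex for every small $B$.

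Given $M$-definable sets $W_1\supseteq\dots\supseteq W_j$, define families $\cI_j^m$ for integers $m\ge0$ as follows. The family $\cI_0^m$ consists of the sets of size at most $m$. For $j\ge1$, an internal set $A$ belongs to $\cI_j^m$ if there is $Z\subseteq W_j$ with $|Z|\le m$ such that
\[
(N(v)\cap W_j)\setminus N(Z)\in\cI_{j-1}^m\qquad\text{for all }v\in A\cap W_j.
\]
Then $\cI_j=\bigcup_m\cI_j^m$ is an ideal over $M$ containing all finite sets, and each $\cI_j^m$ is a piece of it.

\begin{lemma}\label{lem:rank}
If some internal set is not in $\cI_j$, then $j<r$.
\end{lemma}

\begin{proof}
Put $W_0=\UU$. In this proof we consider only $j$-trees whose root lies in $W_j$ and whose vertices of height $i<j$ lie in $W_{i+1}$. Such a tree \emph{avoids} a set $F$ if its root is not in $F$ and its vertices of height $i<j$ are outside $N[F\cap W_{i+1}]$. We show by induction that, if $A\notin\cI_j$ and $F$ is finite, then some $j$-tree rooted in $A$ avoids $F$. This is clear for $j=0$.

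Let $j\ge1$. There is $v\in A\cap W_j$ with $(N(v)\cap W_j)\setminus N(F\cap W_j)\notin\cI_{j-1}$. Otherwise saturation would put all these sets in one $\cI_{j-1}^m$, giving $A\in\cI_j$. Note that $v\notin F$. Delete $F$ from this set and intersect it with a suitable $N_\gamma(v)$, to obtain a stable set $A'\notin\cI_{j-1}$.

Let $\cT$ be the set of $(j-1)$-trees rooted in $A'$ that avoid $F\cup\{v\}$. It is internal, since $G$ has finite components. Relate $\Theta'$ to $\Theta$ if $\Theta$ does not avoid $V(\Theta')$. This relation is simple, and by induction no finite set dominates $\cT$. Lemma~\ref{lem:net}(b) gives $D$ members of $\cT$, each avoiding the others.

Their roots are distinct and non-adjacent. A vertex of height $i<j-1$ in one of them is distinct from, and non-adjacent to, every vertex of height at least $i$ in another, because the latter lies in $W_{i+1}$. For the same reason it is outside $N[v]$. So these trees form with $v$ the required $j$-tree.
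\end{proof}

Call $y$ and $z$ \emph{independent over $M$} if $\cl{My}\cap\cl{Mz}=M$. The next lemma climbs one level of the hierarchy while keeping independence.

\begin{lemma}\label{lem:step}
Let $W_1\supseteq\dots\supseteq W_{j+1}=W$ be $M$-definable, and let $y,z\in W$ be adjacent and independent over $M$. Suppose that $y$ is $\cI_j$-generic over $Mz$ and has no neighbour in $W\cap M$. Then $y$ has a neighbour $z'\in W$ that is $\cI_{j+1}$-generic over $My$ and independent from $y$ over $M$.
\end{lemma}

\begin{proof}
Suppose not. Call an $M$-definable function $\lambda$ \emph{free} if $\lambda(y)\notin M$. A vertex $z'$ is independent from $y$ exactly when $\mu(z')\ne\lambda(y)$ for all $M$-definable $\mu$ and all free $\lambda$. So by saturation there are free functions $\lambda_1,\dots,\lambda_n$, $M$-definable functions $\mu_1,\dots,\mu_n$ and an integer $m$ such that $R(y)\in\cI_{j+1}^m$, where
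\[
R(u)=\{w\in N(u)\cap W:\mu_i(w)\ne\lambda_i(u)\text{ for all }i\le n\}.
\]
Let $Y=\{u\in W:R(u)\in\cI_{j+1}^m\}$, an $M$-definable set containing $y$. Write $S(w)=N(w)\cap Y$ and $S(Z)=N(Z)\cap Y$. For each $u\in Y$ there is $Z_u\subseteq W\cap\cl{Mu}$ with $|Z_u|\le m$ and
\begin{equation}\label{eq:star}
S(w)\setminus S(Z_u)\in\cI_j^m\qquad\text{for all }w\in R(u).
\end{equation}

Let $\cJ_0$ be the ideal over $M$ generated by
\begin{itemize}
\item the members of $\cI_j$;
\item the internal sets on which some free function is constant;
\item the internal sets disjoint from some $M$-definable set containing $y$.
\end{itemize}
By the definition of $R$,
\begin{equation}\label{eq:res}
\{u\in S(w):w\notin R(u)\}\in\cJ_0\qquad\text{for all }w\in W.
\end{equation}
Also $S(z)\notin\cJ_0$. Indeed, if $S(z)$ were covered by finitely many generators, then by elementarity they could be chosen $Mz$-definable. But $y\in S(z)$ lies in no such generator: for the first kind by genericity, for the second by independence, and for the third trivially.

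\smallskip
\emph{Step 1: enlarging the ideal.} For an integer $k\ge0$, a finite set $Z\subseteq W$ and a piece $\cF$ of $\cJ_0$, let $Y_k(Z,\cF)$ be the set of $u\in Y$ for which there is $Z'\subseteq W$ with $|Z'|<k$ and
\[
S(v)\setminus S(Z\cup Z')\in\cF\qquad\text{for all }v\in R(u).
\]
This set grows with $k$, $Z$ and $\cF$. Let $\cJ_k$ consist of the internal sets $A$ with $A\setminus Y_k(Z,\cF)\in\cJ_0$ for some $Z$ and $\cF$. It is an ideal over $M$, and for $k=0$ it is the ideal already defined. By \eqref{eq:star}, every $S(w)$ lies in $\cJ_{m+1}$. So there is a largest $k$ such that $S(w)\notin\cJ_k$ for some $w\in W$. We claim that for each $w\in W$ there is a finite $Z\subseteq W$ such that
\begin{equation}\label{eq:dich}
S(w)\cap S(w')\in\cJ_k\quad\text{or}\quad S(w')\setminus S(Z)\in\cJ_0\qquad\text{for all }w'\in W.
\end{equation}

Since $S(w)\in\cJ_{k+1}$, we can choose $Z$ and $\cF$ with $S(w)\setminus Y_{k+1}(Z,\cF)\in\cJ_0$. Let $w'\in W$ be such that $A=S(w')\setminus S(Z)$ is not in $\cJ_0$. Call $Z'\subseteq W$ \emph{useful} if $|Z'|\le k$ and $A\setminus S(Z')\in\cF$. For such a set, put
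\[
A(Z')=\{a\in A:R(a)\cap Z'\ne\emptyset\}.
\]
By \eqref{eq:res}, $A\setminus A(Z')\in\cJ_0$. Hence any finitely many of the sets $A(Z')$ have a common element. They form an internal family of subsets of $A$, of finite VC-dimension by Lemma~\ref{lem:vc}. By Lemma~\ref{lem:net}(a), some finite $K\subseteq A$ meets all of them. Put $Z^*=Z\cup\bigcup_{a\in K}Z_a$. By \eqref{eq:star}, every useful set contains a vertex $w''$ with $S(w'')\setminus S(Z^*)\in\cI_j^m$.

Let $\cF^*$ be the piece of $\cJ_0$ formed by the unions of a member of $\cF$ and a member of $\cI_j^m$. Take $u\in Y_{k+1}(Z,\cF)$ with $w'\in R(u)$, and let $Z'$ witness its membership. Taking $v=w'$ shows that $Z'$ is useful, so $Z'$ contains a vertex $w''$ as above. Then $Z'\setminus\{w''\}$ witnesses $u\in Y_k(Z^*,\cF^*)$. By \eqref{eq:res} and the choice of $Z$ and $\cF$, this applies to all $u\in S(w)\cap S(w')$ outside a member of $\cJ_0$. Thus $S(w)\cap S(w')\in\cJ_k$, proving \eqref{eq:dich}.

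\smallskip
\emph{Step 2: a maximal separated set.} Apply saturation to \eqref{eq:dich}, first in $w'$ and then in $w$. We obtain an integer $C\ge m$, a piece $\mathcal E\supseteq\cI_j^m$ of $\cJ_k$, and an $M$-definable map $w\mapsto\Gamma(w)\subseteq W$ with $|\Gamma(w)|\le C$, such that
\begin{equation}\label{eq:unif}
S(w)\cap S(w')\in\mathcal E\quad\text{or}\quad S(w')\setminus S(\Gamma(w))\in\mathcal E\qquad\text{for all }w,w'\in W.
\end{equation}
For $w,w'\in W$, write $w\approx w'$ if $S(w)\cap S(w')$ is not a union of $C+1$ members of $\mathcal E$. Call $w$ \emph{big} if $S(w)$ is not a union of $(C+1)^2$ members of $\mathcal E$. Say that $Z\subseteq W$ \emph{covers} $w$ if $|Z|\le C$ and $S(w)\setminus S(Z)\in\mathcal E$. Then:
\begin{enumerate}
\item[(i)] if $Z$ covers $w$ and $w\approx w'$, then $\Gamma(v)$ covers $w'$ for some $v\in Z$;
\item[(ii)] if $Z$ covers a big vertex $w$, then $w\approx v$ for some $v\in Z$.
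\end{enumerate}
For (i), some $v\in Z$ has $S(v)\cap S(w')\notin\mathcal E$, and \eqref{eq:unif} applies. If (ii) failed, $S(w)$ would be a union of $C(C+1)+1$ members of $\mathcal E$.

Let $I$ be a maximal set of big vertices such that no $v\in W$ satisfies $v\approx c$ for two different $c\in I$. The greedy construction in $\NN$ is uniform in the parameters, so we may take $I$ to be $M$-definable.

Choose $z_1\in W$ with $S(z_1)\notin\cJ_k$, and $y_1\in S(z_1)$ that is $\cJ_k$-generic over $Mz_1$. The generators of the third kind show that $y_1$ has the same type as $y$ over $M$. By \eqref{eq:res}, $z_1\in R(y_1)$, so $Z_{y_1}$ covers $z_1$. The vertex $z_1$ is big, and in particular $z_1\approx z_1$. By maximality there are $c\in I$ and $w\in W$ with $z_1\approx w\approx c$, and we choose them in $\cl{Mz_1}$.

Using (i) twice and then (ii), we find $v\in Z_{y_1}$, $v'\in\Gamma(v)$ and $v''\in\Gamma(v')$ with $c\approx v''$. These three sets are finite, so $v''\in\cl{My_1}$. As $c$ is the only member of $I$ with $c\approx v''$, we get $c=\lambda(y_1)$ for an $M$-definable function $\lambda$. Since $c\in\cl{Mz_1}$ and $y_1$ is generic, $\lambda$ is not free. Therefore $c=\lambda(y_1)=\lambda(y)\in M$.

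By \eqref{eq:unif}, $\Gamma(c)$ covers $w$. By (i), $\Gamma(c')$ covers $z_1$ for some $c'\in\Gamma(c)$. Here $\Gamma(c')\subseteq W\cap M$, and genericity gives $y_1\in S(\Gamma(c'))$. So $y_1$, and hence $y$, has a neighbour in $W\cap M$, a contradiction.
\end{proof}

The vertex $z'$ given by Lemma~\ref{lem:step} may have neighbours in $M$, which would prevent us from iterating. The next lemma removes this obstacle.

\begin{lemma}\label{lem:attached}
Let $U$ be $M$-definable, and let $y,z\in U\setminus M$ have no neighbour in $U\cap M$. Call $z'\in U\setminus M$ \emph{attached} if every $M$-definable set containing $y$ contains a neighbour of $z'$ that lies in $M$. Then some $M$-definable set $W$ with $\{y,z\}\subseteq W\subseteq U$ contains no attached vertex.
\end{lemma}

\begin{proof}
Let $\cW$ be the family of $M$-definable sets $W$ with $\{y,z\}\subseteq W\subseteq U$. It is closed under finite intersections, and under deleting $N[F]$ for finite $F\subseteq U\cap M$. Suppose that all its members contain attached vertices.

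Call $z'\in U\setminus M$ \emph{$\gamma$-attached} if every $M$-definable set containing $y$ contains some $x\in M$ with $z'\in N_\gamma(x)$. An attached vertex is $\gamma$-attached for some $\gamma$, since otherwise we could intersect $\tau$ sets witnessing the contrary. Likewise, there is a single $\gamma$ such that every member of $\cW$ contains a $\gamma$-attached vertex. Fix it.

Say that $x$ is \emph{$(d,W,m)$-robust} if, for every $F\subseteq N_\gamma(x)\cap U$ with $|F|\le m$, there is a $d$-tree with root $x$ and all other vertices in $W\setminus N[F]$. For $W\in\cW$ this is an $M$-definable property. Consider the following statements.
\begin{enumerate}
\item[$(\mathrm A_d)$] The vertex $y$ is $(d,W,m)$-robust for all $W\in\cW$ and all $m$.
\item[$(\mathrm B_d)$] If $W\in\cW$ and $P$ is an $M$-definable set containing a $\gamma$-attached vertex, then $M$ contains a $d$-tree with root in $P$ and all other vertices in $W$.
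\end{enumerate}
Statement $(\mathrm A_0)$ is trivial. We show $(\mathrm A_d)\Rightarrow(\mathrm B_{d+1})\Rightarrow(\mathrm A_{d+2})$, which produces an $r$-tree, a contradiction.

Assume $(\mathrm A_d)$, and let $z'\in P$ be $\gamma$-attached. Relate a vertex $a$ to a $d$-tree if $a$ is equal or adjacent to one of its non-root vertices. Let $m$ be given by Lemma~\ref{lem:net} for this simple relation. Since $y$ is $(d,W,m)$-robust, there is a $(d,W,m)$-robust $x\in W\cap M$ with $z'\in N_\gamma(x)$. No set of at most $m$ vertices of $N_\gamma(x)\cap U$ dominates the set of $d$-trees in $W$ rooted at $x$. By Lemma~\ref{lem:net}(a), there are at most $m$ such trees with no vertex of $N_\gamma(x)\cap U$ related to all of them, and we may choose them in $M$. One of them, say $\Theta_1$, is not related to $z'$.

Repeat this with $W\setminus N[V(\Theta_1)]$ in place of $W$, and so on, to obtain $\Theta_1,\dots,\Theta_D$. They form a $(d+1)$-tree with $z'$ as its root. By elementarity, $z'$ can be replaced by a vertex of $P\cap M$. This proves $(\mathrm B_{d+1})$.

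Now assume $(\mathrm B_{d+1})$, and suppose that $y$ is not $(d+2,W,m)$-robust. Take a $\gamma$-attached $z'\in W$. There is $x\in U\cap M$ with $z'\in N_\gamma(x)$ that is not $(d+2,W,m)$-robust either. Choose $F\subseteq N_\gamma(x)\cap U\cap M$ witnessing this. Put
\[
P=(N_\gamma(x)\cap W)\setminus F,\qquad W'=W\setminus N[F\cup\{x\}],
\]
and let $\cT$ be the set of $(d+1)$-trees with root in $P$ and all other vertices in $W'$. Relate $\Theta'$ to $\Theta$ if the root of $\Theta$ lies in $V(\Theta')$, or another vertex of $\Theta$ lies in $N[V(\Theta')]$.

If $F'\subseteq U\cap M$ is finite, then $z'\in P\setminus F'$ and $W'\setminus N[F']\in\cW$. Applying $(\mathrm B_{d+1})$ to these two sets shows that no finite set of members of $\cT$ lying in $M$ dominates $\cT$. By elementarity, no finite subset of $\cT$ does. Lemma~\ref{lem:net}(b) gives $D$ pairwise unrelated members of $\cT$. Their roots and $F$ lie in the stable set $N_\gamma(x)$. So they form with $x$ a $(d+2)$-tree whose non-root vertices lie in $W\setminus N[F]$, contrary to the choice of $F$.
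\end{proof}

\begin{proposition}\label{prop:common}
Let $yz$ be an edge and $M=\cl y\cap\cl z$. Every $M$-definable set $U$ containing $y$ and $z$ contains a vertex of $M$ adjacent to $y$ or to $z$.
\end{proposition}

\begin{proof}
An \emph{obstruction of level $j$} consists of a model $M$, $M$-definable sets $W_1\supseteq\dots\supseteq W_j\supseteq U$, and an ordered pair $(z,y)$ of adjacent vertices of $U$, such that
\begin{itemize}
\item $y$ and $z$ are independent over $M$, and neither has a neighbour in $U\cap M$;
\item $y$ is $\cI_j$-generic over $Mz$.
\end{itemize}
The first condition implies $y,z\notin M$, and thus $y\notin\cl{Mz}$. A counterexample to the proposition is therefore an obstruction of level $0$. The second condition implies $N(z)\notin\cI_j$, so $j<r$ by Lemma~\ref{lem:rank}. Take an obstruction of maximum level $j$.

Let $W\subseteq U$ be given by Lemma~\ref{lem:attached}, put $W_{j+1}=W$, and let $z'\in W$ be given by Lemma~\ref{lem:step}. As $z'$ is adjacent to $y$, it is not in $M$. Since $z'$ is not attached, there is an $M$-definable $Q\subseteq W$ containing $y$ such that $z'$ has no neighbour in $Q\cap M$.

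There is also an $M$-definable $Q'\subseteq W$ containing $z'$ such that $z'$ has no neighbour in $Q'\cap M$. Indeed, if $z'\in N_\gamma(x)$ for some $x\in M$ and some $\gamma$, take $Q'=N_\gamma(x)\cap W$; otherwise take $Q'=W$. The pair $(y,z')$, with $Q\cup Q'$ in place of $U$, is now an obstruction of level $j+1$, a contradiction.
\end{proof}

\subsection*{Edges whose ends have the same type}

We need two more standard facts. In the rest of the paper, functions are the named ones, without parameters.

\begin{lemma}\label{lem:fix}
Let $\sigma$ be an automorphism of $\UU$, and let $a$ be a finite tuple with $\sigma a\ne a$. Then $\sigma a\notin\cl a$, and the tuples $\sigma^na$, $n\in\mathbb Z$, are distinct.
\end{lemma}

\begin{proof}
Code $a$ by one element. For any $f\colon\NN\to\NN$, there is a $3$-colouring of $\NN$ in which $n$ and $f(n)$ have different colours whenever $f(n)\ne n$. The colour classes are named, so $a$ and $\sigma a$ have the same colour. Hence $\sigma a\ne f(a)$. The second assertion holds because $\sigma$ preserves the order.
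\end{proof}

\begin{lemma}\label{lem:amalg}
Given finite tuples $c_0,\dots,c_r$ and an integer $n$, there are tuples $c_\alpha$, indexed by the vertices of $T_{n,r}$, such that:
\begin{itemize}
\item $(c_\alpha,c_\beta)$ has the type of $(c_i,c_{i+1})$ whenever $\alpha$ has depth $i$ and $\beta$ is a child of $\alpha$;
\item $\cl{c_\alpha}\cap\cl{c_\beta}\subseteq\cl{c_\eta}$ whenever $\eta$ lies on the path between $\alpha$ and $\beta$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $c_0$ at the root and add vertices one at a time. Let $B$ consist of the tuples chosen so far, and let $\beta$ be a new child of $\alpha$. The first condition prescribes a type for $c_\beta$ over $c_\alpha$. Add the conditions $f(c_\beta)\ne b$ for all functions $f$ and all $b\in\cl B\setminus\cl{c_\alpha}$. Any finite part of the type has a solution in $\cl{c_\alpha}$, and this solution satisfies the added conditions. So saturation gives $c_\beta$ with $\cl{c_\beta}\cap\cl B\subseteq\cl{c_\alpha}$. The second condition follows by induction.
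\end{proof}

\begin{proposition}\label{prop:finite}
The graph $G$ has finite chromatic number.
\end{proposition}

\begin{proof}
Suppose not. Every partition of $\NN$ into finitely many sets has an edge inside one part. By saturation, there is an edge of $\UU$ whose ends have the same type $p$ over $\emptyset$. Let $x_0$ have type $p$, and consider the models $\cl w\cap\cl{x_0}$, where $w$ is a neighbour of $x_0$ of type $p$.

Every chain of these models has a lower bound among them. Indeed, if $K$ is the intersection of the chain, such a neighbour $w$ can satisfy any finitely many of the conditions $f(w)\ne b$ with $b\in\cl{x_0}\setminus K$, and saturation applies. By Zorn's lemma there is a minimal one,
\[
\Omega=\cl{x_{-1}}\cap\cl{x_0}.
\]
Let $\sigma$ be an automorphism with $\sigma x_{-1}=x_0$, and put $x_n=\sigma^nx_0$ for $n\in\mathbb Z$. Note that $\sigma\Omega=\cl{x_0}\cap\cl{x_1}$. We construct an $r$-tree in each of two cases.

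\smallskip
\emph{Case 1: $\sigma\Omega\ne\Omega$.} By minimality, $\sigma\Omega\not\subseteq\Omega$. So there is a function $f$ with $f(x_0)\in\cl{x_1}\setminus\cl{x_{-1}}$. Apply Lemma~\ref{lem:amalg} to $x_0,\dots,x_r$ with $n=\tau D$, obtaining vertices $u_\alpha$ of type $p$. They are distinct. Otherwise some $u_\beta$ would lie in $\cl{u_\alpha}$, with $\alpha$ the parent of $\beta$, contrary to Lemma~\ref{lem:fix}.

Consider two vertices $\beta,\beta'$ of $T_{n,r}$ that are neither adjacent nor siblings. By symmetry, the path from $\beta$ to $\beta'$ contains the parent $\alpha$ and the grandparent $\eta$ of $\beta$. Then
\[
\cl{u_{\beta'}}\cap\cl{u_\beta}\subseteq\cl{u_\eta}\cap\cl{u_\alpha}\cap\cl{u_\beta}\subsetneq\cl{u_\alpha}\cap\cl{u_\beta},
\]
where $f(u_\alpha)$ shows that the last inclusion is strict. The pair $(u_\alpha,u_\beta)$ has the type of $(x_{-1},x_0)$, so by minimality $u_{\beta'}$ is not adjacent to $u_\beta$. Thus the only extra edges join siblings. Keeping a stable set of $D$ children at each vertex gives an $r$-tree.

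\smallskip
\emph{Case 2: $\sigma\Omega=\Omega$.} Now $\Omega=\cl{x_{n-1}}\cap\cl{x_n}$ for every $n$. If $b\in\Omega$, then by minimality no neighbour $w$ of $x_n$ of type $p$ has $\cl w\cap\cl{x_n}\subseteq\Omega\setminus\{b\}$. Saturation turns this into the following statement.
\begin{enumerate}
\item[$(*)$] For $b\in\Omega$ and $n\in\mathbb Z$, there are a $\emptyset$-definable set $X$ containing all vertices of type $p$, and a finite set $E$ of pairs of functions $(e,\lambda)$ with $\lambda(x_n)\notin\Omega\setminus\{b\}$, such that every neighbour $w\in X$ of $x_n$ satisfies $e(w)=\lambda(x_n)$ for some $(e,\lambda)\in E$.
\end{enumerate}

By Proposition~\ref{prop:common}, a vertex of $\Omega$ is adjacent to $x_0$ or $x_1$. Applying $\sigma^{-1}$ if needed, we get $a\in\Omega$ and $\gamma$ with $x_0\in N_\gamma(a)$. Then $x_n\in N_\gamma(\sigma^na)$ for all $n$. Since $x_0x_1$ is an edge, $\sigma a\ne a$. It follows that $\cl c\ne\Omega$ for every finite tuple $c$ from $\Omega$: otherwise $\sigma c\in\cl c$, so $\sigma$ would fix $c$ by Lemma~\ref{lem:fix}, and hence fix $a$.

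Let $L$ be the set of $\ell\in\mathbb Z$ such that every $\Omega$-definable set containing $x_0$ contains a vertex of $\Omega$ adjacent to $x_\ell$.

The set $L$ contains $1$ or $-1$. Otherwise there are $\Omega$-definable sets $Q_0\ni x_0$ and $Q_1\ni x_1$ such that $x_1$ has no neighbour in $Q_0\cap\Omega$, and $x_0$ has none in $Q_1\cap\Omega$. Then $(Q_0\cap N_\gamma(a))\cup(Q_1\cap N_\gamma(\sigma a))$ contradicts Proposition~\ref{prop:common}.

The set $L$ is also finite. To see this, take $X$ and $E$ from $(*)$ for $b=a$ and $n=0$, and let $\ell\in L$. There is a neighbour $v\in X\cap\Omega$ of $x_\ell$ such that, for each $(e,\lambda)\in E$, we have $e(v)=\sigma^\ell a$ if and only if $e(x_0)=\sigma^\ell a$. Applying $\sigma^\ell$ to $(*)$ gives $(e,\lambda)\in E$ with $e(v)=\lambda(x_\ell)$. This element lies in $\Omega$, so it equals $\sigma^\ell a$. Hence $e(x_0)=\sigma^\ell a$, and $|L|\le|E|$ by Lemma~\ref{lem:fix}.

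Choose $\ell\in L$ with $|\ell|$ maximum, and put $y_k=x_{k\ell}$ and $a_k=\sigma^{k\ell}a$. None of $2\ell,3\ell,\dots$ is in $L$. Intersecting finitely many sets witnessing this, and applying $\sigma^{k\ell}$, we get:
\begin{enumerate}
\item[$(**)$] Every $\Omega$-definable set containing $y_k$ contains a vertex of $\Omega$ that is adjacent to $y_{k+1}$, and to no $y_{k'}$ with $k+2\le k'\le r$.
\end{enumerate}

We now choose $v_0,\dots,v_r\in\Omega$ in turn, obtaining $v_k$ from $(**)$ for a suitable set containing $y_k$. Once $v_h$ is chosen, put $c_h=(v_0,\dots,v_h)$ and pick $b_h\in\Omega\setminus\cl{c_h}$. For $h<k\le r$, let $X_{hk}$ and $E_{hk}$ be given by $(*)$ for $b=b_h$ and $n=k\ell$.

Since $\Omega\subseteq\cl{y_0}$, there are functions $g_k$ with $g_k(y_0)=a_k$. We require $g_k(v_0)=a_k$ for $1\le k\le r$. For $k\ge1$, take a function $f_k$ with $f_k(y_k)=b_{k-1}$, and require:
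\begin{enumerate}
\item[(a)] $v_k$ is adjacent to $v_{k-1}$ and to none of $v_0,\dots,v_{k-2}$;
\item[(b)] $v_k\in N_\gamma(a_k)$ and $f_k(v_k)=b_{k-1}$;
\item[(c)] $v_k\in X_{hk'}$ whenever $h<k<k'\le r$;
\item[(d)] for $h<k$, every neighbour $w\in X_{hk}$ of $v_k$ satisfies $e(w)=\lambda(v_k)$ for some $(e,\lambda)\in E_{hk}$;
\item[(e)] for $h<i<k$ and $(e,\lambda)\in E_{hk}$, if $e(v_i)=\lambda(v_k)$ then $\lambda(v_k)=b_h$.
\end{enumerate}
These are finitely many $\Omega$-definable conditions on $v_k$, and $y_k$ satisfies them all. For (a) this is the earlier use of $(**)$. For (c)--(e) it is $(*)$, since $e(v_i)\in\Omega$. So the choice is possible.

Apply Lemma~\ref{lem:amalg} to $c_0,\dots,c_r$ with $n=D$, and let $u_\alpha$ be the last entry of $c_\alpha$. The tuple $c_\alpha$ lists the vertices $u_\eta$ along the path from the root to $\alpha$. By (b), $v_k\notin\cl{c_{k-1}}$, so the vertices $u_\alpha$ are distinct, as in Case 1. By (a), every path from the root is induced. If $u$ is the vertex at the root, then by (b) the vertices of depth $k\ge1$ all lie in the stable set $N_\gamma(g_k(u))$.

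It remains to consider vertices $\alpha$ and $\beta$ of depths $i<k$, whose deepest common ancestor $\eta$ has depth $h<i$. Suppose that $u_\alpha$ and $u_\beta$ are adjacent. By (c) and (d), which involve no parameters, $e(u_\alpha)=\lambda(u_\beta)$ for some $(e,\lambda)\in E_{hk}$. This element lies in $\cl{c_\alpha}\cap\cl{c_\beta}$, so it equals $g(c_\eta)$ for some function $g$. The tuples $c_\alpha$ and $c_\beta$ extend $c_\eta$ and have the types of $c_i$ and $c_k$. Hence
\[
e(v_i)=g(c_h)=\lambda(v_k).
\]
By (e), $b_h=g(c_h)$, contrary to the choice of $b_h$. So the vertices $u_\alpha$ form an $r$-tree, a contradiction.
\end{proof}

\begin{theorem}\label{thm:main}
For every forest $F$ and every integer $k\ge1$, finite $F$-free graphs with clique number at most $k$ have bounded chromatic number.
\end{theorem}

\begin{proof}
Every forest is an induced subgraph of some $T_{D,r}$, so we may assume $F=T_{D,r}$. We use induction on $k$, the case $k=1$ being trivial. Let $\tau$ be the bound for $k-1$, and suppose that there are finite $F$-free graphs $G_1,G_2,\dots$ with clique number at most $k$ and $\chi(G_n)\ge n$. Their disjoint union is countable, $F$-free and has finite components, and its neighbourhoods are $\tau$-colourable. Its chromatic number is infinite, contrary to Proposition~\ref{prop:finite}.
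\end{proof}

We finally return to oriented graphs. A \emph{hero} is a tournament whose exclusion bounds the dichromatic number of tournaments; heroes are described explicitly in \cite{B13}.

\begin{corollary}\label{cor:di}
Let $F$ be a connected graph and $H$ a tournament, each with at least three vertices. Oriented graphs with no copy of $H$ and no induced orientation of $F$ have bounded dichromatic number if and only if either $F$ is a tree and $H$ is transitive, or $F$ is the three-vertex path and $H$ is a hero.
\end{corollary}

\begin{proof}
If $F$ has a cycle, the class contains all oriented graphs whose underlying graph has large enough girth, and these have unbounded dichromatic number \cite{HM12}. So let $F$ be a tree. If $H$ is transitive, the clique number is bounded and Theorem~\ref{thm:main} applies. If $F$ has three vertices, the class consists of disjoint unions of tournaments with no copy of $H$, and the statement is the definition of a hero.

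In the remaining case, $H$ contains $\vec C_3$ and $F$ contains an induced four-vertex path or claw. The dichromatic number is then unbounded, by \cite[Section 6.1]{ACN21} for the path and by \cite{AK26} for the claw.
\end{proof}

\end{document}
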